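# The noncommutative Aldous theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any von Neumann algebra and $1\le p<2$. We prove that every infinite-dimensional subspace $X$ of $L_p(M)$ contains almost isometric copies of $\ell_q$, where $q$ is the supremum of the types of $X$. This extends the theorems of Aldous and Guerre–Lévy and solves a problem stated by Junge, Kutzarova and Odell. We also prove that every infinite-dimensional subspace of a quotient of $L_p(M)$, $1<p<\infty$, contains some $\ell_q$.

## 1. Introduction

Spaces are complex, subspaces are closed, and $L_p(M)$ is Haagerup's space. Put
$$p_X=\sup\{t: X\text{ has type }t\},\qquad q_X=\inf\{t: X\text{ has cotype }t\}.$$

Aldous [Al] proved that every infinite-dimensional subspace $X$ of commutative $L_1$ contains some $\ell_q$. The copy can be taken almost isometric [DK, KM], and Guerre and Lévy [GL] showed that one can take $q=p_X$. Whether every infinite-dimensional subspace of $L_p(M)$, $1\le p<2$, contains an isomorphic copy of some $\ell_q$ is Problem 0.1 of Junge, Kutzarova and Odell [JKO].

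The best previous results known to me are the following.

* The Krivine–Maurey method [KM] applies to stable spaces. For $p\ne2$, the space $L_p(M)$ is stable exactly when $M$ is of type I [Ma]. A weaker property, asymptotic symmetry, holds for $1<p<\infty$, but it does not force a space to contain any $\ell_q$ [JKO, KuM].
* Raynaud and Xu [RX] settled the case of subspaces for $p>2$. They also proved, for $p\neq 2$, that a subspace containing the spaces $\ell_p^n$ uniformly contains $\ell_p$ almost isometrically.
* Junge and Parcet [JP2] proved the following. If $1\le p<2$ and $X\subset L_p(M)$ does not contain $\ell_p$, then there are $p_1\in(p,2)$, a norm-one $d\in L_1(M)_+$ and a bounded linear map $u:X\to L_{p_1}(M)$ such that
$$x=d^{\nu}u(x)+u(x)d^{\nu}\quad(x\in X),\qquad \nu=1/p-1/p_1. \tag{1.1}$$
* Huang and Zhu [HZ] recently obtained unconditional subsequences of weakly null sequences in $L_p(M)$, $1<p<\infty$. Gao and Huang [GH] showed that a symmetric basic sequence in $L_p(M)$, $p<2$, need not span a space that embeds in commutative $L_p$.

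We solve the problem for all $M$, including type III algebras.

**Theorem A.** *Let $1\le p<2$ and let $X\subset L_p(M)$ be infinite-dimensional. For every $\varepsilon>0$, $X$ contains a subspace $(1+\varepsilon)$-isomorphic to $\ell_{p_X}$.*

**Theorem B.** *Let $1<p<\infty$ and let $X$ be an infinite-dimensional subspace of a quotient of $L_p(M)$. Put $q=p_X$ if $p\le2$, and $q=q_X$ if $p\ge2$. Then $X$ contains a subspace $C_p$-isomorphic to $\ell_q$, where $C_p$ depends only on $p$.*

To my knowledge, Theorem B is new even for commutative $M$.

**Corollary C.** *Let $\mathfrak A$ be a C\*-algebra. Every infinite-dimensional subspace of $\mathfrak A^*$ contains some $\ell_q$ with $1\le q\le 2$. Every infinite-dimensional Banach space quotient of $\mathfrak A$ contains $c_0$ or some $\ell_q$ with $2\le q<\infty$.*

*Proof.* The first assertion is Theorem A for $M=\mathfrak A^{**}$. A nonreflexive quotient contains $c_0$, because C\*-algebras have Pełczyński's property (V) [Pf]. The dual of a reflexive quotient embeds in $L_{p_1}(\mathfrak A^{**})$ by (1.1), so Theorem B applies. ∎

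**Method.** Our starting point is the transference principle of Junge and Parcet [JP1]: up to constants, the norm of a sum of independent copies depends only on the individual summands, and not on the kind of independence. Proposition 4.2 is a version for weak limits. It is a convex-dual form of the noncommutative Rosenthal inequality of [JX].

Each use of transference loses a constant factor, whereas our construction of $\ell_q$ needs infinitely many successive blockings. The main new tool, Theorem 3.1, performs these blockings on convex sets of positive operators, with summable losses. Sections 4–6 deduce Theorem B. Section 7 proves a limit theorem that removes the remaining constant for subspaces.

## 2. Preliminaries

We use standard facts about $L_t(N)$ from [PX, HJX]: duality, the Hölder and Clarkson inequalities, and type $\min(t,2)$. We also use the Khintchine inequality
$$\mathbb E\Big\|\sum\epsilon_jy_j\Big\|_t\le C_t\Big\|\sum y_j^2\Big\|_{t/2}^{1/2}\qquad(y_j=y_j^*,\ 2\le t<\infty).$$
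Elements of $L_t(N)$ are measurable operators over a semifinite crossed product $(\mathcal R,\tau)$. Their singular numbers are [FK, Lemma 4.8]
$$\mu_\lambda(x)=\lambda^{-1/t}\|x\|_t. \tag{2.1}$$

"Minimax" refers to the following case of [Fa]: infimum and supremum commute for a separately affine function on a product of two convex sets, if one set is compact and the function is continuous in that variable.

A *family* in a reflexive space is an indexed set $x=(x_\alpha)$, together with an ultrafilter on the index set, such that $\lim\|x_\alpha\|<\infty$. We usually omit the index. A family is *null* if its weak limit is $0$.

Unless stated otherwise, a sum $x^1+\dots+x^k$ of families has separate indices and carries the iterated limit $\lim_{\alpha_1}\cdots\lim_{\alpha_k}$. Given a sequence or net of families $x^\ell$, we write $\operatorname{Lim}_\ell x^\ell$ for the family $(x^\ell_\alpha)_{\ell,\alpha}$ with limit $\lim_\ell\lim_\alpha$. Here $\ell$ follows an ultrafilter containing the tails.

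Continuous convex functions are weakly lower semicontinuous. Hence replacing one summand by its weak limit does not increase $\lim\|\sum x^j\|$. For null families and any signs, it follows that
$$\tfrac12\lim\Big\|\sum x^j\Big\|\le\lim\Big\|\sum\epsilon_jx^j\Big\|\le2\lim\Big\|\sum x^j\Big\|. \tag{2.2}$$

**Lemma 2.1.** *Let $1<s<\infty$.*

(a) *For $w_j\in L_s(N)_+$ we have $\sum\|w_j\|^s\le\|\sum w_j\|^s$.*

(b) *There is $C_0=C_0(s)\geq1$ such that, for positive families $w^j$ with weak limits $h^j$ and $0<\eta\le1$,*
$$\lim\Big\|\sum w^j\Big\|\le(1+\eta)\Big\|\sum h^j\Big\|+\frac{C_0}{\eta}\Big(\sum\lim\|w^j\|^s\Big)^{1/s}.$$

*Proof.* Let $\rho$ be the row $(w_j^{1/2})_j$. Then $\|\sum w_j\|=\|\rho^*\rho\|\ge\|\operatorname{diag}(w_j)\|$, which is (a).

For (b) we use the usual symmetrization argument. First,
$$\mathbb E\Big\|\sum\epsilon_jw_j\Big\|\le C\Big\|\sum w_j\Big\|^{1/2}\Big(\sum\|w_j\|^s\Big)^{1/(2s)}.$$
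For $s\le2$ this follows from type $s$ and (a). For $s\ge2$ it follows from the Khintchine and Hölder inequalities, since $\sum w_j^2=\rho\operatorname{diag}(w_j)\rho^*$.

Put $U=\lim\|\sum w^j\|$ and $\Delta=(\sum\lim\|w^j\|^s)^{1/s}$. By (2.2) and weak lower semicontinuity,
$$U\le\Big\|\sum h^j\Big\|+4\lim\mathbb E\Big\|\sum\epsilon_jw^j\Big\|\le\Big\|\sum h^j\Big\|+C\sqrt{U\Delta}.$$
Now use $C\sqrt{U\Delta}\le\eta U/2+C^2\Delta/(2\eta)$. ∎

**Lemma 2.2.** *Let $2<r<\infty$, and let $b\in L_r(N)$ be self-adjoint with $\|b\|\le1$. There are a bounded real-linear functional $\psi$, and a positive functional $v$ on $L_{r/2}(N)$ of norm at most $1$, such that*
$$\|b+y\|^r\le\|b\|^r+\psi(y)+C_r\big(v(y^2)+\|y\|^r\big)\qquad(y=y^*\in L_r(N)).$$

*Proof.* Here $\|\cdot\|_2$ refers to $(\mathcal R,\tau)$. By (2.1), $\tau((|x|-1)_+^2)=\kappa_r\|x\|^r$ on $L_r(N)$, with $0<\kappa_r<\infty$.

Write $b=b_0+b_1$, where $b_1=\operatorname{sgn}(b)(|b|-1)_+$. Write $y=y_0+y_1$, where $y_0=y1_{[0,1/2]}(|y|)$. Let $e=1_{[0,1/2]}(|b|)$. Then $b_1e=0$, $\tau(e^\perp)\le2^r$ and $\|y_1\|_2^2=C\|y\|^r$.

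The operator $b_0+ey_0e$ is a contraction. Therefore, with $\zeta=y-ey_0e=e^\perp y+eye^\perp+ey_1e$, we have $\mu_\lambda(b+y)\le1+\mu_\lambda(b_1+\zeta)$. Hence
$$\kappa_r\|b+y\|^r\le\|b_1+\zeta\|_2^2\le\kappa_r\|b\|^r+2\tau(b_1e^\perp y)+2\tau(e^\perp y^2e^\perp)+\|y_1\|_2^2.$$
Finally, (2.1) gives $|\tau(e^\perp we^\perp)|\le\|w\|_{r/2}\int_0^{2^r}\lambda^{-2/r}d\lambda$. This provides $v$. It also shows that $\|e^\perp y\|_2\le C\|y\|$, so the linear term is bounded. ∎

## 3. A selection theorem for convex sets

Let $1<s<\infty$, and let $W$ be a separable real subspace of the self-adjoint part of $L_s(N)$. Let $W_+=W\cap L_s(N)_+$, let $V_+\subset W^*$ be the dual cone, and let $B=\{v\in V_+:\|v\|\le1\}$. The set $B$ is weakly compact, and $\|w\|=\max_{v\in B}v(w)$ for $w\in W_+$.

Let $K_1,K_2,\ldots\subset W_+$ be nonempty convex sets, each at positive distance from $0$. For a finitely supported sequence $b=(b_n)\ge0$ put
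$$K_b=\sum b_nK_n,\qquad g_b(v)=\inf_{w\in K_b}v(w),\qquad |b|=\operatorname{dist}(0,K_b).$$
Then $g_b=\sum b_ng_n$, where $g_n(v)=\inf_{K_n}v$. By minimax, $|b|=\max_Bg_b$.

**Theorem 3.1.** *Suppose that for every $\varepsilon>0$ there is $c_\varepsilon>0$ such that*
$$|b^1+\dots+b^k|\ge c_\varepsilon k^{1-\varepsilon} \tag{3.1}$$
*whenever the $b^j$ have successive supports and $|b^j|=1$. Then there are $v\in B$ and $b^\ell$ supported in $[\ell,\infty)$ such that $|b^\ell|=1$ and $g_{b^\ell}(v)\ge c$ for all $\ell$. The constant $c>0$ depends only on $s$.*

The point is that a single $v$ works for all $\ell$.

### Bodies and profiles

A *body* is a nonempty convex set $L\subset W_+\times[0,\infty)$. We identify $K_b$ with $K_b\times\{0\}$. For $v\in V_+$, $\lambda\ge0$ and $\mu>0$, put
$$L[v,\lambda,\mu]=\inf_{(w,\rho)\in L}\{v(w)+\lambda\|w\|+\mu\rho\}.$$
By minimax,
$$L[v,\lambda,\mu]=\max_{v'\in B}L[v+\lambda v',0,\mu]. \tag{3.2}$$
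On the separable space $\Omega=V_+\times(0,\infty)^2$ we have
$$L[v',\lambda',\mu']\le\max\Big\{1,\frac{\lambda'+\|v-v'\|}{\lambda},\frac{\mu'}\mu\Big\}L[v,\lambda,\mu]. \tag{3.3}$$
Pointwise convergence on $\Omega$ is metrizable for nonnegative functions satisfying (3.3). Those that are *normalized*, meaning equal to $1$ at $(0,1,1)$, form a compact set. Convergence of bodies will mean convergence of these functions.

A *profile* is a limit $\sigma$ of normalized bodies that does not depend on $\mu$. We write it as $\sigma(v,\lambda)$.

Suppose $L_m\to\sigma$, and fix a free ultrafilter on $\mathbb N$. Consider all bounded sequences $(w_m,\rho_m)\in L_m$ with $\rho_m\to0$. Let $\Lambda_\sigma$ be the set of pairs $(h,R)$ such that, for some such sequence, $h=\text{w-lim}\,w_m$ and $R\ge\lim\|w_m\|$. This set is convex, $\|h\|\le R$ on it, and
$$\Lambda_\sigma[v,0,\lambda]=\sigma(v,\lambda). \tag{3.4}$$
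Indeed, "$\ge$" is immediate. For "$\le$", take $(w_m,\rho_m)$ attaining $L_m[v,\lambda,2]$ within $1/m$. Then $(w_m)$ is bounded and
$$\rho_m\le L_m[v,\lambda,2]-L_m[v,\lambda,1]+1/m\to0.$$

A *cell over $\sigma$* is a body
$$\Lambda_\sigma^{k,c}=\{(ch,\ ck^{-1/s'}R):(h,R)\in\Lambda_\sigma\},\qquad k\in\mathbb N,\ c>0.$$
For a Minkowski sum $L=\sum_{i=1}^n\Lambda_{\sigma_i}^{k_i,c_i}$, formulas (3.2) and (3.4) give
$$L[v,\lambda,\mu]=\max_{v'\in B}\sum_ic_i\,\sigma_i(v+\lambda v',k_i^{-1/s'}\mu). \tag{3.5}$$
In particular, these numbers do not depend on the sequences used to define the $\Lambda_{\sigma_i}$.

**Lemma 3.2.** *Let $L$ be such a sum of $n$ cells, and let $L^i_m\to\sigma_i$. For $\mathbf m=(m_{ij})$ put*
$$L_{\mathbf m}=\sum_{i=1}^n\sum_{j=1}^{k_i}\frac{c_i}{k_i}L^i_{m_{ij}}.$$
*For $(v,\lambda,\mu)\in\Omega$ and $0<\eta\le1$, the iterated ultrafilter limit satisfies*
$$L[v,(1-\eta)\lambda,\eta\lambda/n]\le\lim_{\mathbf m}L_{\mathbf m}[v,\lambda,\mu]\le L[v,(1+\eta)\lambda,C_0\lambda/\eta].$$

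*Proof.* Define $\Lambda_{\sigma_i}$ using $(L^i_m)$. Take $(h_i,R_i)\in\Lambda_{\sigma_i}$, with corresponding sequences $(w^i_m,\rho^i_m)$. By Lemma 2.1(b),
$$\lim_{\mathbf m}\Big\|\sum_{i,j}\frac{c_i}{k_i}w^i_{m_{ij}}\Big\|\le(1+\eta)\Big\|\sum_ic_ih_i\Big\|+\frac{C_0}\eta\sum_ic_ik_i^{-1/s'}R_i.$$
The value of $v$ on this sum tends to $v(\sum c_ih_i)$, and the second coordinates tend to $0$. This proves the upper bound.

For the lower bound, let $w=\sum_{i,j}(c_i/k_i)w_{ij}$ with $w_{ij}\in W_+$, and let $v'\in B$. By positivity, Lemma 2.1(a) and Hölder's inequality,
$$\|w\|\ge(1-\eta)v'(w)+\frac\eta n\sum_{i,j}\frac{c_i}{k_i}k_i^{-1/s'}\|w_{ij}\|.$$
Therefore
$$L_{\mathbf m}[v,\lambda,\mu]\ge\sum_{i,j}\frac{c_i}{k_i}L^i_{m_{ij}}\big[v+(1-\eta)\lambda v',\ k_i^{-1/s'}\eta\lambda/n,\ \mu\big].$$
Take the limit, maximize over $v'$, and use (3.5). ∎

### A self-reproducing set of profiles

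Let $\mathcal S_0$ be the set of limits of sequences $K_{b^m}$ with $|b^m|=1$ and $\min\operatorname{supp}b^m\to\infty$. It is nonempty and compact. For $\mathcal S\subset\mathcal S_0$, let $\Theta(\mathcal S)$ be the set of profiles that are limits of normalized cells over members of $\mathcal S$. It is closed, and it increases with $\mathcal S$.

**Lemma 3.3.** *There is a nonempty $\mathcal S\subset\mathcal S_0$ with $\Theta(\mathcal S)=\mathcal S$.*

*Proof.* We first show that $\Theta(\mathcal S_0)\subset\mathcal S_0$. Let cells over members of $\mathcal S_0$ converge to a profile $\sigma$. Apply Lemma 3.2 to each cell, with $n=1$ and approximating bodies of the form $K_b$. The resulting functions $\lim_{\mathbf m}L_{\mathbf m}$ are limits of sets $K_b$ whose supports tend to infinity. Their cluster values at $(v,\lambda,\mu)$ lie between $\sigma(v,(1-\eta)\lambda)$ and $\sigma(v,(1+\eta)\lambda)$ for every $\eta\in(0,1)$. So they converge to $\sigma$. Since $\sigma(0,1)=1$, we may normalize the $b$'s, and $\sigma\in\mathcal S_0$.

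Next we show that $\Theta(\{\sigma\})\ne\emptyset$ for $\sigma\in\mathcal S_0$. Hypothesis (3.1) and the upper bound in Lemma 3.2 give
$$\Lambda_\sigma[0,2,C_0k^{-1/s'}]\ge c_\varepsilon k^{-\varepsilon}.$$
Let $(v_i,\lambda_i)$ be dense in $V_+\times(0,\infty)$. Fix $\ell\ge2$ and put $\Pi(\mu)=\prod_{i\le\ell}\Lambda_\sigma[v_i,\lambda_i,\mu]$. By (3.3), $\Pi(k^{-1/s'})\ge c'_\varepsilon k^{-\varepsilon}$ for every $\varepsilon>0$. Consequently some $k$ satisfies
$$\Pi(\ell k^{-1/s'})\le(1+1/\ell)\,\Pi(\ell^{-1}k^{-1/s'}).$$
Otherwise, for an integer $m\ge\ell^{2s'}$, the numbers $\Pi(\ell m^{-j/s'})$ would decay geometrically in $j$.

Each factor of $\Pi$ is nondecreasing, so it satisfies the same inequality. The normalized cell $L_\ell=\Lambda_\sigma^{k,c}$ thus has
$$L_\ell[v_i,\lambda_i,\ell]\le(1+1/\ell)L_\ell[v_i,\lambda_i,1/\ell]\qquad(i\le\ell).$$
Any cluster point of $(L_\ell)$ is independent of $\mu$, and so lies in $\Theta(\{\sigma\})$.

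By compactness and Zorn's lemma, there is a minimal nonempty closed $\mathcal S\subset\mathcal S_0$ with $\Theta(\mathcal S)\subset\mathcal S$. The set $\Theta(\mathcal S)$ has the same properties, so it equals $\mathcal S$. ∎

The use of a minimal set is inspired by [Al, KM].

### Proof of Theorem 3.1

For $\ell\ge0$ put
$$\eta_\ell=2^{-\ell},\qquad\lambda_\ell=\prod_{j\ge\ell}(1+\eta_j),\qquad\mu_\ell=C_0\lambda_{\ell+1}/\eta_\ell,$$
and let $C_1=\lambda_0+\mu_0+1$. We construct $v_\ell\in V_+$ and sums $L_\ell$ of $n_\ell$ cells over members of $\mathcal S$ such that
$$L_\ell[v_\ell,0,\eta_\ell/n_\ell]>\tfrac12,\qquad L_\ell[0,\lambda_\ell,\mu_\ell]<C_1. \tag{3.6}$$
Start with $v_0=0$, $n_0=1$ and $L_0=\Lambda_\sigma$ for any $\sigma\in\mathcal S$. Then (3.6) follows from (3.4) and $\|h\|\le R$.

Suppose $L_\ell=\sum_i\Lambda_{\sigma_i}^{k_i,c_i}$ is given, and put $n_{\ell+1}=\sum_ik_i$. Take any sequences $L^i_m\to\sigma_i$. Use the lower bound of Lemma 3.2 with $\eta=1$ and the upper bound with $\eta=\eta_\ell$. They give $\mathbf m$, with arbitrarily large entries, such that
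$$L_{\mathbf m}[v_\ell,\eta_\ell,\eta_{\ell+1}/n_{\ell+1}]>\tfrac12,\qquad L_{\mathbf m}[0,\lambda_{\ell+1},\mu_{\ell+1}]<C_1.$$
We apply this twice, each time together with (3.2).

* Since $\mathcal S=\Theta(\mathcal S)$, we can take the $L^i_m$ to be cells over members of $\mathcal S$. This gives $L_{\ell+1}=L_{\mathbf m}$ and $v_{\ell+1}=v_\ell+\eta_\ell v'_\ell$, with $v'_\ell\in B$, satisfying (3.6).
* Since $\mathcal S\subset\mathcal S_0$, we can take the $L^i_m$ to be sets $K_b$. This gives $b^\ell$ supported in $[\ell,\infty)$ and $v''_\ell\in B$ with $|b^\ell|<C_1$ and $g_{b^\ell}(v_\ell+\eta_\ell v''_\ell)>\frac12$.

Put $v=\frac14\sum_\ell\eta_\ell(v'_\ell+v''_\ell)\in B$. Since $4v\ge v_\ell+\eta_\ell v''_\ell$, we have $g_{b^\ell}(v)\ge\frac18\ge|b^\ell|/(8C_1)$. It remains to normalize the $b^\ell$. ∎

## 4. Transference

In Sections 4–6, $X$, $p$ and $q$ are as in Theorem B. The case $p=2$ is trivial, so assume $p\ne2$. Put $r=\max(p,p')$ and $s=r/2$. The constants $c,C$ and those in $\approx$ depend only on $p$.

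Both $X$ and $X^*$ inherit type from the ambient spaces. So $X$ has type $\min(p,2)$ and cotype $\max(p,2)$, and $q$ lies between $p$ and $2$. By the Maurey–Pisier theorem [MP], for each $n$ there are $\xi_1,\dots,\xi_n\in X$ with
$$\tfrac12\|a\|_q\le\Big\|\sum a_j\xi_j\Big\|\le\|a\|_q\qquad(a\in\mathbb R^n). \tag{4.1}$$
Passing to the span of all these vectors, we may assume that $X$ is separable, without changing $q$. There is then a separable subspace $Y\subset L_r(M)$ such that one of the following holds.

* **Case I** ($p<2$): $X\subset Y^*$. We write $\langle\cdot,\cdot\rangle$ for the real part of the duality.
* **Case II** ($p>2$): there is a quotient map $\pi:Y\to X$.

Put $\tilde y=\begin{pmatrix}0&y\\y^*&0\end{pmatrix}$ and
$$Q(y)=\big(\|y\|^r,\ 2^{-2/r}\tilde y^{\,2}\big)\in L_s(\mathbb C\oplus M_2(M)).$$
Note that $y\mapsto2^{-1/r}\tilde y$ is a real-linear isometry with self-adjoint values. Let $W$ be the closed real span of $Q(Y)$, and define $W_+,V_+,B$ as in Section 3.

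The map $Q$ is convex for the order, and $|\theta|^rQ(y)\le Q(\theta y)\le|\theta|^2Q(y)$ for complex $|\theta|\le1$. By Clarkson's inequality,
$$2Q\Big(\frac{y_1+y_2}2\Big)+2Q\Big(\frac{y_1-y_2}2\Big)\le Q(y_1)+Q(y_2). \tag{4.2}$$

Let $v_\circ\in B$ be the first coordinate functional, and let $D_\circ=v_\circ+B$. A *window* is a set $D=\bar v+B$ with $\bar v\in D_\circ$. For $v$ in a window,
$$\|y\|^r\le v(Q(y))\le3(\|y\|^r+\|y\|^2). \tag{4.3}$$
For such $v$ and $x\in X$, define
$$\Phi_v(x)=\sup_{y\in Y}\{\langle x,y\rangle-v(Q(y))\}\ \ \text{(Case I)},\qquad\Phi_v(x)=\inf_{\pi y=x}v(Q(y))\ \ \text{(Case II)}.$$
The symbol $\operatorname{ext}_D$ means $\inf_{v\in D}$ in Case I and $\sup_{v\in D}$ in Case II. Put $\omega_-(t)=\min(t^2,t^p)$ and $\omega_+(t)=\max(t^2,t^p)$.

**Lemma 4.1.** *Let $v$ belong to a window $D$, let $x,S\in X$, and let $z$ be a null family in $X$.*

(a) *$\Phi_v$ is convex and Lipschitz on bounded sets, and $\Phi_v(x)\approx1$ if $\|x\|=1$. For complex $\theta$,*
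$$\omega_-(|\theta|)\Phi_v(x)\le\Phi_v(\theta x)\le\omega_+(|\theta|)\Phi_v(x).$$

(b) *In Case I,*
$$\Phi_v(S+x)+\Phi_v(S-x)\le2\Phi_v(S)+2\Phi_v(x),\qquad\lim\Phi_v(S+z)\le\Phi_v(S)+C\lim\Phi_v(z).$$
*In Case II both inequalities are reversed, with $c$ in place of $C$.*

(c) *If $\|S\|\le1$, there is $v_S\in D$ such that, in Case I,*
$$\lim\|S+z\|^p\ge\|S\|^p+c\lim\Phi_{v_S}(z).$$
*In Case II the reverse inequality holds, with $C$ in place of $c$.*

(d) *Suppose $v\ge\theta v'$, where $v'$ lies in a window and $0<\theta\le1$. Then $\Phi_v\le\theta^{-1}\Phi_{v'}$ in Case I, and $\Phi_v\ge\theta\Phi_{v'}$ in Case II.*

*Proof.* Part (a) follows from (4.3) and the scaling of $Q$. In Case I, for $0<\theta\le1$, substitute $\theta y$ and $\theta^{p-1}y$ for $y$. Part (d) is clear in Case II. In Case I use $\Phi_v(x)\le\theta\Phi_{v'}(x/\theta)$.

The first inequality of (b) follows from (4.2). In Case I the second follows because $\lim\Phi_v(S-z)\ge\Phi_v(S)$. In Case II apply the first inequality to $S+z/2$ and $z/2$, with the same index, and use $\lim\Phi_v(S+z/2)\ge\Phi_v(S)$.

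For (c), Lemma 2.2 gives, for each $y_0\in Y$ with $\|y_0\|\le1$, a functional $\psi$ and $v_S\in D$ such that
$$\|y_0+y\|^r\le\|y_0\|^r+\psi(y)+Cv_S(Q(y)).$$
In Case II take for $y_0$ a lift of $S$ of the same norm. Then $\|S+x\|^p+\|S-x\|^p\le2\|S\|^p+C\Phi_{v_S}(x)$, and we conclude as in (b).

In Case I choose $y_0$ with $\langle S,y_0\rangle=\|S\|^p=\|y_0\|^r$. Young's inequality gives $r\langle S,y\rangle\le\|y_0+y\|^r-\|y_0\|^r$, which forces $\psi=r\langle S,\cdot\rangle$. Hence
$$\tfrac1p\|S+x\|^p\ge\langle S+x,y_0+y\rangle-\tfrac1r\|y_0+y\|^r\ge\tfrac1p\|S\|^p+\langle x,y_0\rangle+\langle x,y\rangle-Cv_S(Q(y)).$$
Take the supremum over $y$, use (a), and let $x$ run through $z$. ∎

A *string* is a finite sequence $\mathbf a=(a_1,\dots,a_k)$ of scalars. For a null family $x$, let $\mathbf a\cdot x$ be the null family $\sum_j a_jx_{\alpha_j}$, and put
$$\|\mathbf a\|_x=\lim\|\mathbf a\cdot x\|,\qquad\varphi_x(\mathbf a,v)=\sum_j\lim\Phi_v(a_jx).$$

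**Proposition 4.2 (transference).** *For every window $D$,*
$$c\,\omega_-(\|\mathbf a\|_x)\le\operatorname{ext}_D\varphi_x(\mathbf a,\cdot)\le C\omega_+(\|\mathbf a\|_x).$$

*Proof.* Let $\mathbf y=(y^1,\dots,y^k)$ be families in $Y$ indexed like $x$, and put $w(\mathbf y)=\sum_j\text{w-lim}\,Q(y^j)$. The Khintchine inequality and Lemma 2.1(b) give
$$\lim\mathbb E\Big\|\sum\epsilon_jy^j\Big\|\le C\big(\|w(\mathbf y)\|^{1/2}+\|w(\mathbf y)\|^{1/r}\big). \tag{4.4}$$

In Case I put $t(\mathbf y)=\sum_j\lim_\alpha\langle a_jx_\alpha,y^j_\alpha\rangle$. Let $A(\mathbf a)$ be the set of all $(t(\mathbf y),w)$ with $w\in w(\mathbf y)+W_+$. In Case II let $K(\mathbf a)$ be the union of the sets $w(\mathbf y)+W_+$ over all $\mathbf y$ with $\pi y^j_\alpha=a_jx_\alpha$.

These sets are convex. By (4.3), nearly optimal vectors in the definition of $\Phi_v$ stay bounded. Hence, in the two cases respectively,
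$$\varphi_x(\theta\mathbf a,v)=\sup_{(t,w)\in A(\mathbf a)}\{\theta t-v(w)\}\quad(\theta\in\mathbb R),\qquad\varphi_x(\mathbf a,v)=\inf_{K(\mathbf a)}v. \tag{4.5}$$

If $\|\mathbf a\|_x=0$, all terms vanish. Otherwise, by Lemma 4.1(a), we may assume $\|\mathbf a\|_x=1$.

In Case I, Lemma 4.1(a,b) gives $\varphi_x(\mathbf a,v)\ge c$ for all $v\in D$. Conversely,
$$t(\mathbf y)=\lim\mathbb E\Big\langle\sum\epsilon_ja_jx_{\alpha_j},\sum\epsilon_jy^j_{\alpha_j}\Big\rangle.$$
So (2.2) and (4.4) give $t\le C(\|w\|^{1/2}+\|w\|^{1/r})$ on $A(\mathbf a)$. By minimax, $\inf_D\varphi_x(\mathbf a,\cdot)\le\sup_{A(\mathbf a)}(t-\|w\|)\le C$.

In Case II, Lemma 4.1(a,b) gives $\varphi_x(\mathbf a,v)\le C$ for all $v\in D$. By (2.2) and (4.4), $\|w\|\ge c$ on $K(\mathbf a)$. By minimax, $\sup_D\varphi_x(\mathbf a,\cdot)\ge c$. ∎

Given a window $D$ and $v^*\in D$, call a null family $z$ *regular* if
$$\lim\Phi_{v^*}(\theta z)\approx\theta^q\approx\operatorname{ext}_{v\in D}\lim\Phi_v(\theta z)\qquad(0<\theta\le1).$$
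By Proposition 4.2, a regular family satisfies $\|\mathbf a\|_z\approx\|\mathbf a\|_q$.

**Lemma 4.3.** *Let $x$ be a null family and $(\mathbf a^\ell)$ a sequence or net of strings. Suppose that for each $0<\theta\le1$, eventually in $\ell$,*
$$\varphi_x(\theta\mathbf a^\ell,v^*)\approx\theta^q\approx\operatorname{ext}_D\varphi_x(\theta\mathbf a^\ell,\cdot). \tag{4.6}$$
*Then $\operatorname{Lim}_\ell\,\mathbf a^\ell\cdot x$ is regular. In particular this holds if $x$ is regular and $\frac12\le\|\mathbf a^\ell\|_q\le1$.*

*Proof.* Put $z^\ell=\mathbf a^\ell\cdot x$. Fix $k$, let $\theta=k^{-1/q}$, and take $\ell$ large. By Proposition 4.2, the concatenation of $k$ copies of $\theta\mathbf a^\ell$ has $\|\cdot\|_x\approx1$. Applying the same proposition to the family $z^\ell$, we get $\operatorname{ext}_{v\in D}\lim\Phi_v(\theta z^\ell)\approx\theta^q$.

In Case I, therefore, $\lim\Phi_v(\theta z^\ell)\ge c\theta^q$ for every $v\in D$. Lemma 4.1(b) gives $\lim\Phi_{v^*}(\theta z^\ell)\le C\theta^q$. In Case II the opposite bounds hold. All these bounds pass to the limit in $\ell$, and they extend to all $\theta\le1$ by monotonicity. ∎

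## 5. Existence of a regular family

**Proposition 5.1.** *There are a window $D$, an element $v^*\in D$, and a regular family in $X$.*

*Proof.* Let $\mathbf f_k$ be the string with $k$ entries equal to $k^{-1/q}$.

**Step 1: a family with the right growth.** Take vectors as in (4.1), $v\in D_\circ$ and $k\ge1$. By Lemma 4.1(a,b), the sum of $\Phi_v(k^{-1/q}\xi_j)$ over any $k$ indices is at least $c$ in Case I and at most $C$ in Case II. So, with fewer than $k$ exceptions, the $\xi_j$ satisfy
$$k\Phi_v(k^{-1/q}\xi_j)\ge c\ \ \text{(Case I)},\qquad k\Phi_v(k^{-1/q}\xi_j)\le C\ \ \text{(Case II)}.$$
Also, for a real functional $f$ of norm one, $|f(\xi_j)|<\delta$ with at most $\delta^{-q'}$ exceptions.

Since $n$ in (4.1) is arbitrary, any finite set of these requirements is met by a single vector. Indexing by such finite sets, we obtain a null family $x$. By Proposition 4.2, $\|\mathbf f_k\|_x\ge c$ in Case I and $\|\mathbf f_k\|_x\le C$ in Case II. Now use (2.2), with type $t<q$ in Case I and cotype $t>q$ in Case II. We obtain
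$$\|\mathbf f_k\|_x=k^{o(1)}.$$
From now on we omit the subscript $x$.

**Step 2: almost dilation-invariant blocks.** This is the approximate eigenvector idea of Krivine [Kr]. Let $\gamma_l=\|\mathbf f_{2^l}\|^r=2^{o(l)}$. For each $\varepsilon>0$ there are $0\le i<j$ with
$$\gamma_i+\gamma_j\le\varepsilon\sum_{i<l<j}\gamma_l.$$
Otherwise, enlarging an interval symmetrically about $m$ would give $\sum_{l\le2m}\gamma_l\ge(1+\varepsilon)^m\gamma_m$ for all $m$.

Let $\mathbf u$ be the concatenation of the $\mathbf f_{2^l}$, $i\le l<j$. Let $\mathbf e$ be the concatenation of $\mathbf f_{2^i}$ and $\mathbf f_{2^j}$. Divide both by $\|\mathbf u\|$. By (2.2) and cotype $r$, we then have $\|\mathbf u\|=1$ and $\|\mathbf e\|\le C\varepsilon^{1/r}$. Telescoping gives
$$|2\varphi(2^{-1/q}a\mathbf u,v)-\varphi(a\mathbf u,v)|\le\varphi(a\mathbf e,v)\qquad(a\ge0). \tag{5.1}$$

Choose such pairs $\mathbf u_n,\mathbf e_n$, $n\geq1$, with $\|\mathbf e_n\|\le\varepsilon_n\le 1$. Put $F_n=\varphi(\mathbf u_n,\cdot)$ and $R_n=2^{n^2}$. By Proposition 4.2 there are $v_n,v_n'\in D_\circ$ with $F_n(v_n)\approx1$ and $\varphi(\mathbf e_n,v_n')\le C\varepsilon_n$. Define
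$$\bar v=\sum_n2^{-n-1}(v_n+v_n'),\qquad D=\bar v+B.$$
Choose the $\varepsilon_n$ small enough. Then Proposition 4.2 and Lemma 4.1(a,d) give, for all $v\in D$,
$$c2^{-n}\le F_n(v)\le C2^n,\qquad\varphi(a\mathbf e_n,v)\le R_n^{-2r}\quad(0\le a\le2R_n). \tag{5.2}$$

Consider $a^{-q}\varphi(a\mathbf u_n,v)$ at the $O(n^2)$ integer powers of $2^{1/q}$ in $[1/(2R_n),2R_n]$. By (5.1) and (5.2), it varies there by at most $Cn^2R_n^{-r}$. This is less than $F_n(v)/2$ for large $n$. By monotonicity,
$$\tfrac14a^qF_n(v)\le\varphi(a\mathbf u_n,v)\le4a^qF_n(v)\qquad(R_n^{-1}\le a\le R_n). \tag{5.3}$$
For $a\le R_n^{-1}$, both $\varphi(a\mathbf u_n,v)$ and $a^qF_n(v)$ are at most $C2^n/R_n$, which is summable. Here and below we discard finitely many $n$ as needed.

For finitely supported $a=(a_n)\ge0$, let $\mathbf z(a)$ be the concatenation of the strings $a_n\mathbf u_n$, and let $F_a=\sum a_n^qF_n$. There are numbers $\delta_\ell\to0$ such that
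$$\tfrac14F_a-\delta_\ell\le\varphi(\mathbf z(a),\cdot)\le4F_a+\delta_\ell\quad\text{on }D, \tag{5.4}$$
whenever $a$ is supported in $[\ell,\infty)$ and $a_n\le R_n$ for all $n$. By (5.2), the last condition holds if $\operatorname{ext}_DF_a\le C$. Normalizing $\operatorname{ext}_DF_a=1$ and applying Proposition 4.2, we obtain for all $a$
$$\|\mathbf z(a)\|^q\approx\operatorname{ext}_DF_a. \tag{5.5}$$

**Step 3: selection in Case II.** Let $K_n=K(\mathbf u_n)$. By (4.5), $g_n=F_n$ on $D$. Since $|b|\le\sup_Dg_b\le3|b|$, formula (5.5) gives $|b|\approx\|\mathbf z((b_n^{1/q}))\|^q$. For every $t>q$, cotype $t$ and (2.2) bound the left side of (3.1) below by $c_tk^{q/t}$.

Let $v$ and $b^\ell$ be given by Theorem 3.1. With $v^*=\bar v+v$ and $a_n^\ell=(b_n^\ell)^{1/q}$, we have
$$F_{a^\ell}(v^*)\approx1\approx\operatorname{ext}_DF_{a^\ell}. \tag{5.6}$$

**Step 4: selection in Case I.** Let $K_n=\{w:(1,w)\in A(\mathbf u_n)\}$. Fix $v\in D$. The function $t\mapsto\inf\{v(w):(t,w)\in A(\mathbf u_n)\}$ is finite, even and convex, and (4.5) identifies its conjugate. Therefore
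$$g_n(v)=\sup_{a\ge0}\{a-\varphi(a\mathbf u_n,v)\}.$$
By (5.3), the expression in braces is at least $a/2$ when $a^{q-1}F_n(v)=1/8$. It is nonpositive when $a^{q-1}F_n(v)=4$, and hence, by concavity, for all larger $a$. For large $n$ both points lie in $[R_n^{-1},R_n]$, by (5.2). Thus
$$F_n\approx g_n^{1-q}\quad\text{on }D.$$
Hölder's inequality and (5.5) now give
$$\sum a_nb_n^{1/q'}\le C\inf_{v\in D}F_a(v)^{1/q}g_b(v)^{1/q'}\le C\|\mathbf z(a)\|\,|b|^{1/q'}. \tag{5.7}$$

Suppose $|b|=1$ and $v\in D$ satisfies $g_b(v)\ge c$; such a $v$ always exists. Put $a_n=b_n^{1/q}g_n(v)/g_b(v)$. Then
$$\sum a_nb_n^{1/q'}=1,\qquad F_a(v)\approx g_b(v)^{1-q}\le C. \tag{5.8}$$
In particular $\|\mathbf z(a)\|\le C$.

Do this for each of $k$ successive normalized $b^j$, and apply (5.7) to the sums. For $1<t<q$, type $t$ and (2.2) yield
$$k\le C_tk^{1/t}|b^1+\dots+b^k|^{1/q'}.$$
This is (3.1). Take $v,b^\ell$ from Theorem 3.1, put $v^*=\bar v+v$, and define $a^\ell$ from $b^\ell$ and $v^*$ as above. Then (5.5), (5.7) and (5.8) give (5.6).

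**Step 5.** In both cases put $\mathbf z^\ell=\mathbf z(a^\ell)$. By (5.4) and (5.6), these strings satisfy (4.6). By Lemma 4.3, $z=\operatorname{Lim}_\ell\mathbf z^\ell\cdot x$ is regular. ∎

## 6. Proof of Theorem B

Let $z$ be regular. Put $(\Phi^+,\Phi^-)=(\Phi_{v^*},\|\cdot\|^p)$ in Case I, and interchange the two functions in Case II. By Lemma 4.1(b,c), for $\|S\|\le1$ and complex $|a|\le1$,
$$\lim\Phi^+(S+az)\le\Phi^+(S)+C|a|^q,\qquad\lim\Phi^-(S+az)\ge\Phi^-(S)+c|a|^q.$$

Fix a small $\delta>0$. Choose members $z_1,z_2,\ldots$ of the family inductively. We require that $z_n$ satisfy both inequalities, without the limits and with error at most $c\delta2^{-n-1}$, for all $|a|\le1$ and all $S$ in the unit ball of $\operatorname{span}(z_1,\dots,z_{n-1})$. This is possible by compactness, since $\Phi^\pm$ are Lipschitz on bounded sets.

Let $\sum_{j\le m}|a_j|^q=\delta$ and $S_n=\sum_{j\le n}a_jz_j$. If $\delta=\delta(p)$ is small enough, induction and Lemma 4.1(a) give $\Phi^+(S_n)\le(C+c)\delta$ and $\|S_n\|\le1$ for all $n$. Then $\Phi^-(S_m)\ge c\delta/2$, so $\|S_m\|\approx1$. By homogeneity, $(z_n)$ is $C_p$-equivalent to the unit vector basis of $\ell_q$. ∎

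## 7. Proof of Theorem A

Let $q=p_X$. If $q=p$, then $X$ contains $\ell_p$, since otherwise (1.1) would give it type $p_1>p$. The result then follows from [RX]. So assume $q>p$. Then (1.1) holds, and as before we may assume that $X$ is separable.

Let $(\mathcal R,\tau)$ be the crossed product of $M$. Give $M_2(\mathcal R)$ the trace $\frac12\mathrm{Tr}\otimes\tau$, also denoted $\tau$. In this section, norms of operators with a subscript are tracial norms. Put
$$G(S)=\tau\big(|S|^2(1+|S|^2)^{-1}\big).$$
Then $G(\tilde S)=G(S)$. By (2.1), $G(x)=\kappa\|x\|^p$ on $X$, with $0<\kappa<\infty$.

For self-adjoint $S$ let $R_S=(S+i)^{-1}$. We have $G(S)=\|R_S-R_0\|_2^2$ and $\mu_t(R_S-R_{S'})\le\min(2,\mu_t(S-S'))$. Hence
$$|G(S)^{1/2}-G(S')^{1/2}|\le\|R_S-R_{S'}\|_2\le3G(S-S')^{1/2}. \tag{7.1}$$
Passing to $\tilde S$, the outer inequality holds without self-adjointness. Also $G(S-eSe)\le2\tau(e^\perp)$ for every projection $e$.

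Call a real-linear map $A$ on $X$ *$\varepsilon$-accurate* if
$$|G(Ax)^{1/2}-(\kappa\|x\|^p)^{1/2}|\le\varepsilon\qquad(\|x\|\le2).$$
The function $t\mapsto G(tAx)$ is nondecreasing for $t\ge0$. So it suffices to find, for each small $\varepsilon$, an $\varepsilon$-accurate $A$ and vectors $y_n\in X$ with
$$\Big|G\Big(A\sum a_ny_n\Big)^{1/2}-\kappa^{1/2}\Big|\le2\varepsilon\qquad\text{whenever }\|a\|_q=1. \tag{7.2}$$

### Step 1: a tracial model

With the notation of (1.1), put $d_\delta=d^\nu1_{[\delta,1/\delta]}(d)$ and $Jx=d_\delta u(x)+u(x)d_\delta$. Then
$$\mu_{4t}(x-Jx)\le2\|u\|\,\|x\|\,t^{-1/p_1}\mu_t(d^\nu-d_\delta).$$
The last factor is at most $t^{-\nu}$ and tends to $0$ with $\delta$. By dominated convergence and (7.1), $J$ is $\varepsilon/3$-accurate for small $\delta$.

Fix $1<p_2<p_1$. The operator $d_\delta$ is bounded and its support has finite trace. So $J$ maps $X$ boundedly into $L_1(\tau)\cap L_{p_2}(\tau)$. It is an isomorphic embedding into $L_{p_2}(\tau)$, because $G(S)\le\|S\|_{p_2}^{p_2}$.

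Replace $\mathcal R$ by a subalgebra with separable predual on which $\tau$ is semifinite and whose $L_{p_2}$-space contains $JX$. Apply Section 5 to $JX$, with exponent $p_2$, $r=p_2'$ and $Y=L_r(\mathcal R,\tau)$. We keep its notation, transported to $X$ by $J$. Constants may now depend on all objects fixed so far.

By the Hahn–Banach theorem there is $h\in L_{s'}(\tau)_+$ such that
$$v^*(Q(y))\le3\|y\|_r^r+\tau\big(h(y^*y+yy^*)\big).$$
Let $e=1_{[0,\lambda]}(h)$, with $\lambda$ so large that $A_1x=\widetilde{e(Jx)e}$ is $2\varepsilon/3$-accurate. For contractions $y=eye$ we have $v^*(Q(y))\le(3+2\lambda)\|y\|_2^2$.

Write $S=e(Jx)e$ in polar form as $U|S|$. Test the definition of $\Phi_{v^*}(x)$ on a small multiple of $\min(|S|,1)U^*$. With $m(t)=\min(t^2,|t|)$, this gives
$$\tau(m(A_1x))\le C\Phi_{v^*}(x). \tag{7.3}$$

### Step 2: uniform integrability at all scales

Let $x$ now denote the null family of Section 5. Put
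$$H(\mathbf a)=\sum_j\text{w-lim}\ m(A_1(a_jx)),$$
with weak limits in $L_{p_2}$. By (7.3), $\tau(H(\mathbf a))\le C\varphi(\mathbf a,v^*)$. Thus $H_\ell=H(\mathbf z^\ell)$ is bounded in $L_1$. The telescoping used for (5.1) also applies to $H$. Together with (5.2), it gives
$$\|H(\theta\mathbf z^\ell)-\theta^qH_\ell\|_1\to0\qquad(\theta=2^{-j/q},\ j=0,1,\dots). \tag{7.4}$$

We use the usual subsequence splitting argument. Pass to a subsequence such that $\beta_j=\lim_\ell\tau(H_\ell1_{(2^j,\infty)}(H_\ell))$ exists for every $j$, and let $\beta=\inf\beta_j$. After a further subsequence and relabelling, $\tau(H_\ell1_{(2^\ell,\infty)}(H_\ell))\to\beta$. We form $z$ along this subsequence.

Put $e'=\bigwedge_{\ell\ge\ell_0}1_{[0,2^\ell]}(H_\ell)$. Then $\tau(1-e')\le C2^{-\ell_0}$, so $A=e'A_1(\cdot)e'$ is $\varepsilon$-accurate for large $\ell_0$. If $0\le E\le4$ and $\tau(E)<\infty$, then
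$$\limsup_\ell\tau(e'Ee'H_\ell)\le\omega(\tau(E)),\qquad\omega(t):=\inf_j\{2^jt+4(\beta_j-\beta)\}. \tag{7.5}$$
Note that $\omega(t)\to0$ as $t\to0$.

**Claim.** *For $0<|a|\le1$ and $K\ge1$, there is a self-adjoint decomposition $A(az_\alpha)=\zeta_\alpha+\xi_\alpha$ in $L_1$, with $\xi$ null in $L_2$, such that for all $E$ as above*
$$\lim\|\zeta\|_1\le CK^{1-q}|a|^q,\quad\lim\|\xi\|_2^2\le CK^2|a|^q,\quad\lim\tau(E\xi^2)\le CK^2|a|^q\omega(\tau(E)). \tag{7.6}$$

Choose $\theta=2^{-j/q}$ with $K'=|a|/\theta\in[K,2K]$. For each entry $b$ of $\mathbf z^\ell$, split $A_1(abx)$ spectrally into the part of modulus greater than $K'$ and the rest. The modulus of the first part is at most $K'm(A_1(\theta bx))$. The square of the second is at most $K'^2m(A_1(\theta bx))$.

Subtract from each part its weak limit; the two weak limits cancel. Sum over the entries, compress by $e'$, and take $\operatorname{Lim}_\ell$. Centering at most doubles the limiting $L_1$-norm. In a Hilbert space it does not increase limiting norms, and it makes the summands asymptotically orthogonal. So the first two bounds follow from (7.3) and (4.6), and the third from (7.4) and (7.5). This proves the claim.

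### Step 3: equicontinuity

The function $\Gamma=G\circ A$ is Lipschitz on $X$, because $G(S)=\operatorname{Im}\tau(R_S-R_0)$ is $1$-Lipschitz on self-adjoint elements of $L_1$.

For a family $y$ in $X$, define $P_yF(x)=\lim F(x+y)$. Then $P_{y+y'}=P_yP_{y'}$. So the class $\mathcal G=\{P_y\Gamma: y\text{ a family}\}$ is invariant under all these operators. Put
$$\mathcal A_aF=|a|^{-q}(P_{az}F-F).$$

**Claim.** *The functions $\mathcal A_aF$, for $F\in\mathcal G$ and $0<|a|\le1$, are uniformly bounded and uniformly equicontinuous on $X$.*

Let $S,S'\in L_1$ and $\xi\in L_1\cap L_2$ be self-adjoint. Write $R,R',\bar R,\bar R'$ for the resolvents of $S,S',S+\xi,S'+\xi$. Since $\tau(\xi)$ is real, the resolvent identity gives
$$G(S+\xi)-G(S)=-\operatorname{Im}\tau((R^2+1)\xi)+\operatorname{Im}\tau(R\xi\bar R\xi R). \tag{7.7}$$
Here $\|R^2+1\|_2\le2G(S)^{1/2}$, and the last term has modulus at most $\|\xi\|_2^2$.

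Put $T=R'-R$. Using $R\xi\bar R=\bar R\xi R$ and its primed version, we obtain
$$R'\xi\bar R'\xi R'-R\xi\bar R\xi R=R'\xi\bar R'\xi T+\bar R'\xi T\xi\bar R+T\xi\bar R\xi R.$$
So replacing $S$ by $S'$ changes the last term of (7.7) by at most $2(\|T\xi\|_2+\|T^*\xi\|_2)\|\xi\|_2$.

Now let $F=P_y\Gamma$. Take $S=A(x+y_\gamma)$, $S'=A(x'+y_\gamma)$ and $\xi=\xi_\alpha$, and apply $\lim_\alpha\lim_\gamma$. The linear term of (7.7) vanishes, because $R^2+1$ has a weak limit in $L_2$ and $\xi$ is null. By (7.1), the weak\* limits $E$ of $T^*T$ and $TT^*$ satisfy $0\le E\le4$ and $\tau(E)\le C\|x-x'\|$. Adding $\zeta$ changes $G$ by at most $\|\zeta\|_1$.

Thus (7.6) gives $|\mathcal A_aF|\le C$ and
$$|\mathcal A_aF(x)-\mathcal A_aF(x')|\le CK^{1-q}+CK^2\omega(C\|x-x'\|)^{1/2}.$$
Since $q>1$ and $K$ is arbitrary, the claim follows.

### Step 4: a stable limit

All error terms below are uniform on $X$ and over $F\in\mathcal G$. Let $\mathbf a$ be a string with $t=\|\mathbf a\|_q^q\le1$. We have
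$$P_{\mathbf a\cdot z}F-F=\sum_j|a_j|^qP_{a_1z}\cdots P_{a_{j-1}z}\mathcal A_{a_j}F.$$
By regularity, the partial sums of $\mathbf a\cdot z$ have limiting norm at most $Ct^{1/q}$. Step 3 therefore gives
$$P_{\mathbf a\cdot z}F=F+\sum_j|a_j|^q\mathcal A_{a_j}F+o(t)\qquad(t\to0). \tag{7.8}$$

We now average over scales and phases. Take a Følner net of finite sets $I$ in the discrete abelian group $\mathbb C\setminus\{0\}$. Let $\mathbf b^I$ be a string containing each $b\in I$ exactly $\lfloor|b|^{-q}/|I|\rfloor$ times. After multiplying each $I$ by a small scalar, we may assume that $I$ lies in the unit disc and $\|\mathbf b^I\|_q\to1$.

By Lemma 4.3, $z'=\operatorname{Lim}_I\mathbf b^I\cdot z$ is regular. Define pointwise
$$\mathcal AF=\lim_I|I|^{-1}\sum_{b\in I}\mathcal A_bF.$$
These functions have the bound and modulus of continuity from Step 3. By (7.8) and the Følner property, $P_{az'}F=F+|a|^q\mathcal AF+o(|a|^q)$. Telescoping once more,
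$$P_{\mathbf a\cdot z'}F=F+t\mathcal AF+o(t),\qquad t=\|\mathbf a\|_q^q. \tag{7.9}$$

Next use Lindeberg's replacement argument. Fix $t>0$ and $k$. Take two strings with sufficiently small entries and with $\|\cdot\|_q^q$ close to $t$. Cut each into $k$ consecutive pieces with $\|\cdot\|_q^q$ close to $t/k$, and exchange the pieces one at a time. The operators $P_y$ preserve $\mathcal G$ and contract uniform distances. So by (7.9) the total error is $k\cdot o(t/k)$, plus an arbitrarily small amount.

Letting $k\to\infty$, we conclude that $P_{\mathbf a\cdot z'}F$ converges to a limit $T_tF$ as $\|\mathbf a\|_\infty\to0$ and $\|\mathbf a\|_q^q\to t$. The convergence is uniform on $X$ and over $\mathcal G$. Put $T_0F=F$.

The family $z''=\operatorname{Lim}_k\mathbf f_k\cdot z'$ is regular by Lemma 4.3, so $\lim\|z''\|>0$. It satisfies $P_{az''}F=T_{|a|^q}F$ for all complex $a$. Hence $T_t$ preserves $\mathcal G$, and concatenating strings gives $T_tT_{t'}=T_{t+t'}$.

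Let $y$ be the positive multiple of $z''$ with $\lim\|y\|=1$, in the original norm of $X$. Put $\Gamma_t=P_{t^{1/q}y}\Gamma$. The map $(t,x)\mapsto\Gamma_t(x)$ is uniformly continuous, and
$$P_{ay}\Gamma_t=\Gamma_{t+|a|^q}.$$
By compactness we can choose members $y_1,y_2,\ldots$ of $y$ inductively so that
$$|\Gamma_t(S+ay_n)-\Gamma_{t+|a|^q}(S)|\le\varepsilon^22^{-n}$$
for $0\le t\le1$, $|a|\le1$, and all $S=\sum_{j<n}a_jy_j$ with $|a_j|\le1$.

Let $a$ be finitely supported with $\|a\|_q=1$. Removing the terms of $\sum a_ny_n$ one at a time, starting from the last, we get
$$\Big|\Gamma\Big(\sum a_ny_n\Big)-\Gamma_1(0)\Big|\le\varepsilon^2.$$
Since $A$ is $\varepsilon$-accurate and $\lim\|y\|=1$, we have $|\Gamma_1(0)^{1/2}-\kappa^{1/2}|\le\varepsilon$. This proves (7.2), and Theorem A. ∎
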